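\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bE}{{\mathbb E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\bt}{{\mathbf t}}
\newcommand{\br}{{\mathbf r}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\cut}{\operatorname{cut}}
\newcommand{\Tr}{\operatorname{Tr}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\title{Sub-ballistic transport and polynomial localisation length in the Chalker--Coddington model}
\author{Claude}
\date{Autonomous unpublished manuscript}

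\begin{document}
\maketitle

\begin{abstract}
We prove upper bounds on transport in unitary networks with independent uniform phases, using neither a small parameter nor time reversal invariance. For the Chalker--Coddington model at every value of its parameter, the critical one included, the transmission through a slab decays at least like a power of its thickness, the mean displacement grows at most like a power of time smaller than one, and the localisation length on a cylinder is at most polynomial in the perimeter. For Coined Quantum Walks on $\bZ^d$ whose coin has no vanishing entry, the mean asymptotic speed along each axis is determined by the flux per unit area. Ballistic transport thus survives the disorder exactly when topology enforces it.
\end{abstract}

\section{Introduction}

This paper is concerned with the speed of propagation in two families of disordered unitary networks: the Chalker--Coddington model of the quantum Hall transition \cite{CC}, and Coined Quantum Walks on $\bZ^d$. In both, a particle moves along directed links, picks up a random phase on each link, and is scattered by a unitary matrix at each node.

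Asch, Bourget and Joye \cite{ABJ} identified a topological source of transport in these models. If the flux operator
\[
\Phi=U^*PU-P
\]
is trace class and has a non zero index, then the evolution $U$ carries a current and its absolutely continuous spectrum fills the unit circle. They also found a projection with non zero index in the critical Chalker--Coddington model. There $\Phi$ is not compact and their theorem gives no spectral information. The converse question is whether a disordered network can sustain ballistic motion which is not forced by a net flux.

The answer is negative in the regimes where localisation is known. These include the Chalker--Coddington model far from its critical point \cite{ABJ2} and walks close to fully localising ones \cite{J,JSW}; see \cite{CFV} for the relation between point spectrum and ballistic motion. On a cylinder of perimeter $2M$ the localisation length $\xi_M$ of the Chalker--Coddington model is finite \cite{ABJ1}. The proof gives no rate, and the dependence on $M$ is posed there as a problem. The recent preprint \cite{O} on point spectrum for the planar Anderson model is non perturbative, but it works with symmetric scattering matrices, a symmetry which the models considered here lack. To our knowledge, nothing better than the trivial linear bound on the displacement was available at the quantum Hall critical point.

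We prove that, whatever the reflection and transmission amplitudes $r,t\neq0$ of the Chalker--Coddington model, there are $\alpha>0$ and $C<\infty$ such that
\[
\bE\,\langle U^Ne,|X|\,U^Ne\rangle\le C N^{1/(1+\alpha)},\qquad \xi_M\le CM^{66},
\]
for a particle started on a link $e$ at the origin and all $N,M\ge1$; see Theorem \ref{thm:main}. The exponents are not the expected ones. At the critical point one conjectures $\alpha=1$ and $\xi_M\asymp M$, and we do not reach this.

Our tool is the Fourier expansion in the random phases. It turns averaged quantum probabilities into sums of positive weights, indexed by classes of trajectories called pictures. Unitarity allows one to stop a picture at the first or the last visit of a set, and the weights of disjoint pictures multiply. These properties suffice to run arguments developed for the self-avoiding walk: if crossings of a large region were too abundant, we could glue them into more returning pictures than conservation of probability permits.

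Section \ref{sec:general} develops this calculus and proves the power law for networks with lattice symmetries, Theorem \ref{thm:general}. In Section \ref{sec:qw} we show, without symmetry assumptions, that the ballistic speed of a disordered Quantum Walk is fixed by its flux, Theorem \ref{thm:qw}. Section \ref{sec:cc} treats the Chalker--Coddington model on the plane and on the cylinder.

\section{General results}\label{sec:general}

Let $d\ge2$. A \emph{network} is a directed graph with node set $\bZ^d$ whose links join nearest neighbours, with $n$ incoming and $n$ outgoing links at each node. Multiple links are allowed. A link $e$ goes from $e^-$ to $e^+$. Each node $x$ carries a matrix $S_x\in U(n)$, and each link a phase $z_e$ uniformly distributed on $S^1$. All these variables are independent; the $S_x$ may be deterministic. On $\ell^2$ of the links we set
\[
U\ket e:=z_e\sum_{f:\,f^-=e^+}S_{e^+}(f,e)\ket f,\qquad X_j\ket e:=e^+_j\ket e .
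\]
We always assume that the graph and the law of the $S_x$ are invariant under the \emph{even} translations, those with even coordinate sum. We put
\[
\kappa:=\min_{x,e,f}\bE|S_x(f,e)|^2 .
\]

Transport is described by three quantities. The first is the displacement $\Delta(N)\in\bZ^d$ after $N$ steps. It is distributed as $f^+-e^+$, where $e$ is uniform among the $2n$ links of a period cell and $f$ has probability $\bE|\langle f,U^Ne\rangle|^2$.

The second is the trace per unit area $\nu_j$ of the flux operator $U^*P_jU-P_j$, with $P_j=\chi(X_j>0)$. By unitarity of the $S_x$, it is the number of links per unit area which cross $\{x_j=\frac12\}$ forwards, minus the number which cross it backwards.

For the third, let $\Lambda\subset\bZ^d$ and $U_\Lambda:=U\chi(X\in\Lambda)$. If $e$ enters and $f$ leaves $\Lambda$, the scattering amplitude is
\[
\Sigma^\Lambda_{fe}:=\sum_{m\ge0}\langle f,U_\Lambda^me\rangle .
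\]
We shall see that this orthogonal series converges in mean square. The transmission $\tau_j^+(L)$ of the slab $\Lambda=\{1\le x_j\le L\}$ is the sum, per unit area, of $\bE|\Sigma^\Lambda_{fe}|^2$ over the links $e$ coming from $\{x_j=0\}$ and $f$ going to $\{x_j=L+1\}$. The transmission in the opposite direction is $\tau_j^-(L)$.

\begin{definition}
The \emph{mirrors} are the hyperplanes $x_j=s$, $s\in\bZ+\frac12$, and $x_i\pm x_j=s$, $s\in\bZ$, $i\ne j$. A network is \emph{mirror symmetric} if there is at most one link from any node to any other and if, for the reflection $\sigma$ in any mirror:
\begin{enumerate}
\item for every link $e$ there is a link $\tilde e$ from $\sigma e^+$ to $\sigma e^-$;
\item the matrices $(S_{\sigma x}(\tilde e,\tilde f))_{f,e}$ and $(S_x(f,e))_{f,e}$ have the same law, up to multiplication of rows and columns by phases.
\end{enumerate}
\end{definition}

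This is a property of the law of the model, not of individual samples. Throughout, $c$ and $C$ denote positive numerical constants which may change from line to line.

\begin{thm}\label{thm:general}
Let $U$ be the evolution of a network, $j\in\{1,\dots,d\}$ and $L,N\ge1$.
\begin{enumerate}
\item One has $\tau_j^+(L)-\tau_j^-(L)=\nu_j$ and
\[
\frac{|\nu_j|}{n}N\le\bE|\Delta_j(N)|\le L+\frac{\tau_j^+(L)+\tau_j^-(L)}{n}N .
\]
\item If the network is mirror symmetric and $\kappa>0$, then with $\alpha=c\kappa^3$
\[
\tau_j^\pm(L)\le CL^{-\alpha},\qquad \bE|\Delta_j(N)|\le CN^{1/(1+\alpha)} .
\]
\end{enumerate}
\end{thm}

The proof and the applications rest on the following notions. A \emph{trajectory} of length $m\ge0$ is a sequence of links $\gamma=(e_0,\dots,e_m)$ with $e_{i-1}^+=e_i^-$. Its \emph{nodes} are $e_0^+,\dots,e_{m-1}^+$, its \emph{end points} are $e_0^-$ and $e_m^+$, and its \emph{inner links} are $e_1,\dots,e_{m-1}$. A \emph{picture} $\pi$ is the class of all trajectories with a given length, first link, last link and multiset of inner links. Its weight is
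\[
w(\pi):=\bE\Big|\sum_{\gamma\in\pi}\ \prod_{i=1}^mS_{e_i^-}(e_i,e_{i-1})\Big|^2 ,
\]
and the weight of a family is the sum of the weights of its members.

For sets of nodes $A,B$ disjoint from $\Lambda$, we denote by $[A|\Lambda|B]$ the family of pictures with $e_0^-\in A$, all nodes in $\Lambda$, and $e_m^+\in B$. A link written in place of $A$ or $B$ prescribes the first or the last link. The symbol $w_m$ denotes the weight of the members of length $m$. A set is \emph{thin} if it is invariant under a group of even translations, possibly trivial, and finite modulo this group. Slabs and finite sets are thin.

\begin{prop}\label{prop:pictures}\
\begin{enumerate}
\item $\bE|\langle f,U_\Lambda^me\rangle|^2=w_m[e|\Lambda|f]$ for all links $e,f$.
\item (Conservation.) $w[e|\Lambda|\Lambda^c]\le1$. Equality holds if $\Lambda$ is contained in a thin set which does not contain $e^-$.
\item (Stopping.) If $K\subset\Lambda$ and equality holds in item 2 for $e$ and $\Lambda\setminus K$, then
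\[
w[e|\Lambda|B]\le w[e|\Lambda\setminus K|B\cup K].
\]
\item (Factorisation.) If the last link of $\pi$ is the first link of $\pi'$ and the two pictures have no common node, then their concatenation $\pi\pi'$ is a picture of weight $w(\pi)w(\pi')$.
\end{enumerate}
Items 2 and 3 also hold backwards, with the last link prescribed instead of the first.
\end{prop}

\begin{rem}
Pictures, and the fact that their weights do not depend on the domain, were introduced for the Chalker--Coddington model by Bettelheim, Gruzberg and Ludwig \cite{BGL}, in their heuristic theory of conformal restriction. The decomposition of paths at cuts goes back to Kesten \cite{K}. The strategy for item 2 of Theorem \ref{thm:general}, gluing crossings into returning paths while controlling the number of cuts, is due to Krachun and Panagiotis \cite{KP}, following Glazman and Manolescu \cite{GM}. They treat the self-avoiding walk on the hexagonal lattice. Here unitarity takes the place of the parafermionic identity available in that model.
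\end{rem}

\begin{proof}[Proof of Proposition \ref{prop:pictures}]
Reversing all links and transposing all matrices gives a network with the same weights. Each statement therefore implies its backward version.

1. Expand the matrix element over trajectories. The trajectory $\gamma$ carries the monomial $z_{e_0}\cdots z_{e_{m-1}}$. For fixed $e,f,m$, two trajectories carry the same monomial exactly when they belong to the same picture, and distinct monomials are orthogonal.

2. With $P=\chi(X\in\Lambda)$, unitarity gives $\|U_\Lambda^{k+1}e\|=\|PU_\Lambda^ke\|$. Hence
\begin{equation}\label{eq:balance}
\bE\|U_\Lambda^me\|^2=1-\sum_{k<m}w_k[e|\Lambda|\Lambda^c],
\end{equation}
which proves the inequality. For the equality we must show that the left side tends to zero. By item 1 it increases with $\Lambda$, so we may assume that $\Lambda$ is thin and that $e$ enters it. The backward inequality gives $w[\Lambda^c|\Lambda|f]\le1$ for every link $f$. Sum this over the finitely many classes of links with $f^+\in\Lambda$. By translation invariance the sum dominates $\sum_m\bE\|PU_\Lambda^me\|^2$, which is therefore finite.

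3. With $B'=\Lambda^c\setminus B$,
\[
w[e|\Lambda|B]\le1-w[e|\Lambda|B']\le1-w[e|\Lambda\setminus K|B']=w[e|\Lambda\setminus K|B\cup K].
\]

4. We may assume that both lengths are positive. Among the inner links of the concatenation, only the common link joins the two node sets, and it occurs once. Every trajectory with these data thus splits uniquely into a trajectory of $\pi$ and one of $\pi'$. The sum of amplitudes is then a product of two independent factors.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}, item 1]
Let $A=\{x_j\le0\}$, $\Lambda=\{1\le x_j\le L\}$ and $B=\{x_j>L\}$. All sums over infinite families are taken per unit area. Then $\tau_j^+(L)=w[A|\Lambda|B]$. By conservation, the number of links from $A$ to $\Lambda$ is $w[A|\Lambda|A]+\tau_j^+(L)$, and the number of links from $\Lambda$ to $A$ is $w[A|\Lambda|A]+\tau_j^-(L)$. This proves the first identity.

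Let $\Tr$ be the expected trace per node, which is cyclic on bounded covariant operators. By telescoping,
\[
n\,\bE\Delta_j(N)=\Tr(U^{-N}X_jU^N-X_j)=N\Tr(U^*X_jU-X_j)=N\nu_j .
\]
This gives the lower bound.

For the upper bound let $e^+\in A$. The pictures of length $N$ which start with $e$ have total weight one. Subtracting those which never reach $B$ and using \eqref{eq:balance}, we get
\[
\bE\|\chi(X\in B)U^Ne\|^2\le\sum_{m=1}^Nw_m[e|B^c|B].
\]
Fix $m$ and a last link $f$. A picture counted on the right has its nodes in $B^c$, but not all of them in $\Lambda$. The backward version of \eqref{eq:balance}, applied to $B^c$ and to $\Lambda$, yields
\[
\sum_{e:\,e^+\in A}w_m[e|B^c|f]\le\sum_{k<m}\big(w_k[A\cup B|\Lambda|f]-w_k[B|B^c|f]\big)\le w[A|\Lambda|f].
\]
By translation invariance it follows that
\[
n\,\bE(\Delta_j(N)-L)_+=\sum_{e:\,e^+\in A}\bE\|\chi(X\in B)U^Ne\|^2\le N\tau_j^+(L).
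\]
Adding the same estimate for the opposite direction completes the proof.
\end{proof}

\subsection{Gluing pictures across mirrors}

Suppose now that the network is mirror symmetric. A mirror maps a picture $\pi$ to the reflected and reversed picture $\tilde\pi$, and $w(\tilde\pi)=w(\pi)$. Products of two mirrors preserve weights without reversal. In particular this holds for quarter turns about the centres of plaquettes.

Let $\cF$ be a family of pictures whose nodes lie strictly on one side of a mirror $\cL$ and whose last links meet $\cL$. If $\pi,\pi'\in\cF$ have the same last link, we may glue $\pi$ to $\tilde\pi'$. If this link crosses $\cL$, it is the first link of $\tilde\pi'$. If it ends at a node of $\cL$, we insert this node, at the cost of a factor at least $\kappa$. When at most $k$ last links occur, factorisation and the Cauchy--Schwarz inequality show that the glued pictures have total weight at least
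\begin{equation}\label{eq:glue}
w(\cF)^2/k\quad\text{in the first case},\qquad \kappa\,w(\cF)^2/k\quad\text{in the second}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:general}, item 2]
We work in the coordinates $x_1,x_2$. If $d>2$, a subset of $\bZ^2$ stands for its product with $\bZ^{d-2}$, and links and pictures are counted modulo the even translations which fix $x_1$ and $x_2$.

\medskip\noindent\emph{Step 1: escape probabilities.}
For a link $e$ pointing upwards from $(a,b)$ and $k\ge0$, define a box and its base by
\[
Q_e(k)=\{|x_1-a|\le k,\ b<x_2\le b+k\},\qquad \partial_e(k)=\{|x_1-a|\le k,\ x_2=b\}.
\]
For the three other directions, rotate this definition. Put
\[
D_e(k):=1-w[e|Q_e(k)|\partial_e(k)],\qquad D(k):=\sum_eD_e(k),
\]
where the sum runs over the upward links from $(0,0)$ and $(1,0)$. The function $D$ is non increasing, $1\le D(0)\le4$, and by symmetry $D_e\le D$ for links in all four directions. Stopping on $\Lambda\setminus Q_e(k)$ shows that
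\begin{equation}\label{eq:escape}
w[e|\Lambda|B]\le D(k)\quad\text{if }(\Lambda\cup B)\cap\partial_e(k)=\emptyset\text{ and }B\cap Q_e(k)=\emptyset .
\end{equation}
In particular $\tau_j^\pm(L)\le D(L)$. It suffices to prove $D(k)\le C(1+k)^{-\alpha}$; the bound on $\Delta_j(N)$ then follows from item 1 with $L=\lceil N^{1/(1+\alpha)}\rceil$.

Let $\ell$ be one of the linear forms $x_1$, $-x_1$, $x_2-x_1$. Define $b_\ell(k)$ as the supremum of $w[e|\Lambda|B]$ for
\[
\Lambda=\{s<\ell<s+k\},\qquad B=\{\ell>s+k\},
\]
over $s\in\bZ+\frac12$ and the links $e$ from $\{\ell<s\}$ to $\Lambda$. We claim that
\begin{equation}\label{eq:bridge}
b_\ell(k)\le\frac Ck\sum_{i=0}^kD(i),\qquad k\ge1 .
\end{equation}
For $\ell=\pm x_1$ this follows from \eqref{eq:escape}, and for $k<10$ it is trivial. Otherwise let $m=\lfloor k/10\rfloor$. The translates of $e$ by $(i,i)$, $0\le i<m$, start in an $m\times m$ square $A$. By backward stopping,
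\[
m\,w[e|\Lambda|B]\le w[A\setminus\Lambda|\Lambda|B]\le w[A|\Lambda\setminus A|B].
\]
If a link $e'$ leaves a side of $A$ at distance $i$ from the nearest end of that side, then $\partial_{e'}(i)\subset A$ and $Q_{e'}(i)$ misses $B$. By \eqref{eq:escape} the right side is at most $C\sum_{i<m}D(i)$, which proves \eqref{eq:bridge}.

\medskip\noindent\emph{Step 2: choice of a scale.}
Let $0<\alpha\le\frac12$. Suppose that some integer $R\ge48$ satisfies
\begin{equation}\label{eq:record}
(1+k)^\alpha D(k)\le(1+R)^\alpha D(R)\qquad\text{for }0\le k\le R .
\end{equation}
We shall derive a contradiction for $\alpha=c\kappa^3$. This will show that $(1+k)^\alpha D(k)$ never exceeds its maximum over $k<48$, which is the desired bound.

Put $\Gamma:=(1+R)D(R)$. By \eqref{eq:record} and \eqref{eq:bridge},
\begin{equation}\label{eq:gamma}
\Gamma\ge1,\qquad\sum_{k=0}^RD(k)\le C\Gamma,\qquad\sum_{k=1}^Rb_\ell(k)\le C\Gamma .
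\end{equation}
Let $h$ be the largest even integer with $12h\le R$, so that $1+R\le30(1+h)$. We call $\{x_2=0\}$ the floor, and write $\square=[1,6h]^2$.

\medskip\noindent\emph{Step 3: the number of cuts.}
A number $s\in\bZ+\frac12$ is an \emph{$\ell$-cut} of $\pi$ if exactly one inner link of $\pi$, counted with multiplicity, crosses $\{\ell=s\}$, and if it does so in the direction of increasing $\ell$. The picture then splits uniquely at this link into two pictures without common nodes. Denote the number of $\ell$-cuts by $\cut_\ell(\pi)$.

Let $s_0\in\bZ+\frac12$. Let $\cF$ be a family of pictures which start from the floor, have their nodes in $\square\cap\{\ell<s_0\}$, and end by crossing $\{\ell=s_0\}$. Split a member with first link $e$ at a cut $s$; note that $1\le s_0-s\le R$. By \eqref{eq:escape}, the possible first parts have total weight at most $D(\lfloor(s-\ell(e^-))/2\rfloor)$. For each of them, the possible second parts have total weight at most $b_\ell(s_0-s)$. Summing over $e$ and $s$ and using \eqref{eq:gamma}, we find
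\[
\sum_{\pi\in\cF}w(\pi)\cut_\ell(\pi)\le C\Gamma^2 .
\]
By Markov's inequality,
\begin{equation}\label{eq:fewcuts}
w(\cF)\ge\varepsilon\Gamma\quad\Longrightarrow\quad w\big(\{\pi\in\cF:\cut_\ell(\pi)\le C\Gamma/\varepsilon\}\big)\ge\varepsilon\Gamma/2 .
\end{equation}

\medskip\noindent\emph{Step 4: turning by a right angle.}
Let $\cL$ be a vertical mirror. A \emph{turn towards} $\cL$ is a picture which starts from the floor at distance at least $h$ from $\cL$, has all its nodes in $\square$ and on one side of $\cL$, and ends by crossing $\cL$. We claim that for $\cL=\{x_1=\frac12\}$ or $\cL=\{x_1=3h+\frac12\}$ there is a family of turns, all on the same side of $\cL$, of weight at least $c\kappa\Gamma$.

Consider
\[
\Lambda=\{1\le x_1\le3h,\ 1\le x_2<x_1+h\}
\]
and the links $e$ which enter $\Lambda$ from the floor with abscissa in $(h,2h]$. Since $\Lambda\subset Q_e(R)$, conservation shows that the pictures which start with these links and leave $\Lambda$ elsewhere than through the floor have weight at least $\frac h2D(R)\ge c\Gamma$. If a third of this weight leaves through one of the two vertical sides, the claim holds.

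Otherwise, pictures of weight at least $c\Gamma$ have an end point $(y-h,y)$ with $h<y\le4h$. Take $\ell=x_2-x_1$. By \eqref{eq:fewcuts} and the pigeonhole principle, there is a subfamily $\cF$ of weight at least $c\Gamma$ with the following properties. Each member has at most $C\Gamma$ cuts. For any two members the end points have the same parity, and their heights satisfy $|y-y'|\le h$ and $y\equiv y'\bmod2$.

Given $\pi,\pi'\in\cF$, translate $\pi$ horizontally by $h+y'-y$ and $\pi'$ by $h+y-y'$. These are even numbers in $[0,2h]$. The translate of $\pi$ ends at $x=(y',y)$ and has its nodes in $\square\cap\{\ell<\ell(x)\}$. Apply the mirror $\{x_1=x_2\}$ to the translate of $\pi'$. The image starts from $x$, has its nodes in $\square\cap\{\ell>\ell(x)\}$, and ends by crossing $\{x_1=\frac12\}$. Joining the two pictures at the node $x$ produces a turn towards $\{x_1=\frac12\}$, of weight at least $\kappa\,w(\pi)w(\pi')$.

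This turn has at most $\cut_\ell(\pi)+\cut_\ell(\pi')+2\le C\Gamma$ cuts, and $\ell(x)-\frac12$ is one of them. The turn together with this cut determines $x$, hence both translations, hence $(\pi,\pi')$. So each turn arises from at most $C\Gamma$ pairs. The turns obtained have total weight at least $\kappa\,w(\cF)^2/(C\Gamma)\ge c\kappa\Gamma$, as claimed.

\medskip\noindent\emph{Step 5: returning to the floor.}
Apply \eqref{eq:fewcuts}, with $\ell=\pm x_1$, to the family of Step 4. We get a family of turns of weight at least $c\kappa\Gamma$, each with at most $C\Gamma/\kappa$ cuts. At most $Ch$ last links occur. By \eqref{eq:glue}, gluing across $\cL$ produces pictures from the floor to the floor of total weight at least $c\kappa^2\Gamma^2/h$.

Translate each of them horizontally, by an even amount, so that it starts from $(0,0)$ or $(1,0)$. A translated picture has at most $C\Gamma/\kappa$ cuts, and one of them marks the translate of $\cL$. It therefore has at most $C\Gamma/\kappa$ preimages. The translated pictures thus have weight at least
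\[
c\kappa^3\Gamma/h\ge c\kappa^3D(R).
\]
If $e$ is the first link of such a picture, it belongs to $[e|Q_e(R)|\partial_e(R)]$. It does not belong to $[e|Q_e(h)|\partial_e(h)]$, since its end points are at least $2h$ apart. Hence
\[
D(h)-D(R)\ge c\kappa^3D(R).
\]
On the other hand, \eqref{eq:record} gives $D(h)\le30^\alpha D(R)$ and $D(R)>0$. This is a contradiction if $\alpha$ is a small enough numerical multiple of $\kappa^3$.
\end{proof}

\subsection{Backscattering between adjacent slabs}

The following lemma requires no mirror symmetry and will be used in both applications.

\begin{lem}\label{lem:back}\
\begin{enumerate}
\item If $\Lambda$ is thin, the rows and columns of $\Sigma^\Lambda$ are almost surely unit vectors. If $\Lambda$ is finite, $\Sigma^\Lambda$ is almost surely unitary.
\item Let $\Lambda$ and $\Lambda'$ be consecutive slabs in direction $j$, of thickness $L$ and $L'$. For links $e$ from $\Lambda$ to $\Lambda'$ and $f$ from $\Lambda'$ to $\Lambda$ put
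\[
p_e=\sum_a|\Sigma^\Lambda_{ea}|^2,\qquad q_f=\sum_b|\Sigma^\Lambda_{bf}|^2,
\]
where $a$ and $b$ run over the links on the side of $\Lambda$ opposite to $\Lambda'$. Then, with the sum taken per unit area,
\begin{equation}\label{eq:back}
\tau_j^+(L)-\tau_j^+(L+L')\ge\sum_{e,f}\bE(p_eq_f)\,w[e|\Lambda'|f].
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
1. Let $P=\chi(X\in\Lambda)$, let $\varphi$ be finitely supported on the entering links, and let $\psi=(1-\rho U_\Lambda)^{-1}\varphi$ with $0<\rho<1$. In $\psi=\varphi+\rho UP\psi$ the two terms have disjoint supports. Hence
\[
\|(1-P)\psi\|^2=\|\varphi\|^2-(1-\rho^2)\|P\psi\|^2\le\|\varphi\|^2 .
\]
Letting $\rho\to1$ shows that $\Sigma^\Lambda$ is almost surely a contraction. By conservation, its rows and columns have mean square norm one. Both assertions follow.

2. By conservation, the left side of \eqref{eq:back} is the weight of the pictures in $\Lambda\cup\Lambda'$ from some $a$ to some $b$ which visit $\Lambda'$. Keep only those which cross the interface exactly twice, along $e$ and then $f$. They index the terms of the Fourier series of $\Sigma^\Lambda_{bf}\Sigma^{\Lambda'}_{fe}\Sigma^\Lambda_{ea}$, so their weight is the mean square of this product. The matrix $\Sigma^\Lambda$ depends only on the $S_x$ with $x\in\Lambda$ and on the phases of the links pointing to nodes of $\Lambda$. It is therefore independent of $\Sigma^{\Lambda'}$. Summing over $a,b,e,f$ gives \eqref{eq:back}.
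\end{proof}

\section{Quantum Walks: ballistic currents are topological}\label{sec:qw}

Assign to each vector $\ket i$ of the canonical basis of $\bC^n$ a unit vector $v(i)\in\bZ^d$, $d\ge2$, in such a way that each of the $2d$ directions occurs. On $\ell^2(\bZ^d;\bC^n)$ consider
\begin{equation}\label{eq:qw}
U=\mathbf{TCZ},\qquad\mathbf T\ket{x,i}=\ket{x+v(i),i},\qquad\mathbf Z\ket{x,i}=z_{x,i}\ket{x,i}.
\end{equation}
Here $\mathbf C$ is multiplication by coins $C(x)\in U(n)$, which are i.i.d.\ or constant, and the $z_{x,i}$ are independent uniform phases, independent of the coins. The case $n=2d$ is the simple Quantum Walk of \cite{ABJ}, with the type of disorder studied in \cite{J}.

If $\ket{x,i}$ is identified with a link from $x-v(i)$ to $x$, then \eqref{eq:qw} is a network with $S_x=C(x)$. Its flux is
\[
\nu=\sum_{i=1}^nv(i)\in\bZ^d ,
\]
which does not depend on the coin.

\begin{thm}\label{thm:qw}
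Assume that no entry of the coin vanishes almost surely. Then for every $j$
\[
\lim_{L\to\infty}\tau_j^\pm(L)=\max(\pm\nu_j,0),\qquad\lim_{N\to\infty}\frac{\bE|\Delta_j(N)|}{N}=\frac{|\nu_j|}{n}.
\]
In particular the motion is ballistic if and only if $\nu\neq0$, and it is never ballistic for a simple Quantum Walk.
\end{thm}

\begin{proof}
Apply Lemma \ref{lem:back} to $\Lambda_L=\{-L<x_j\le0\}$ and $\Lambda'=\{x_j=1\}$, and write $p_e^L,q_f^L$ for the resulting variables. By item 1 of the lemma,
\[
p_e^L=1-\sum_f|\Sigma^{\Lambda_L}_{ef}|^2,\qquad q_f^L=1-\sum_e|\Sigma^{\Lambda_L}_{ef}|^2,
\]
where $e$ and $f$ run over the links of the interface. Increasing $L$ only adds orthogonal terms to the Fourier series of $\Sigma_{ef}^{\Lambda_L}$. So each row and column of this reflection matrix converges in mean square, as an $\ell^2$ vector. It follows that $p_e^L\to p_e^\infty$ and $q_f^L\to q_f^\infty$ in mean, all these variables taking values in $[0,1]$.

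The sequence $\tau_j^+(L)$ is non increasing, so the left side of \eqref{eq:back} tends to zero. Any $e$ and $f$ are joined by a self-avoiding trajectory in $\Lambda'$, so $w[e|\Lambda'|f]>0$ because $\kappa>0$. Hence $p_e^\infty q_f^\infty=0$ almost surely for all $e,f$.

Thus almost surely $p^\infty\equiv0$ or $q^\infty\equiv0$. Both events are invariant under the translations along the interface, which act ergodically, so one of them has probability one. Since $\tau_j^+(L)$ and $\tau_j^-(L)$ are the sums per unit area of $\bE p_e^L$ and $\bE q_f^L$, one of them tends to zero. Item 1 of Theorem \ref{thm:general} now gives both limits.
\end{proof}

The hypothesis on the coin cannot be omitted: for the identity coin every basis state moves along a straight line. For coins which respect the lattice symmetries, Theorem \ref{thm:general} provides a rate.

\begin{cor}\label{cor:qw}
Let $n=2d$ and index the coin by directions. Suppose that the coins are Haar distributed in $U(2d)$, or that they are constant, with non zero entries $C_{v'v}$ which depend only on the scalar product $v'\cdot v$. Then there is $\alpha>0$ such that $\bE|\Delta(N)|=O(N^{1/(1+\alpha)})$.
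\end{cor}

\begin{proof}
A mirror with linear part $\sigma$ maps a link of direction $v$ to a link of direction $-\sigma v$. In both cases $(C_{-\sigma v,-\sigma v'})_{v',v}$ has the law of $(C_{v'v})_{v',v}$, and $\kappa>0$.
\end{proof}

\begin{example}
The Grover coin $C_{v'v}=\frac1d-\delta_{v'v}$ satisfies the hypothesis of Corollary \ref{cor:qw} in every dimension $d\ge2$.
\end{example}

\section{Transport on the plane and on the cylinder, the Chalker--Coddington model}\label{section:cc}\label{sec:cc}

Orient the edges of $\bZ^2$ so that horizontal links point to even nodes and vertical links point to odd nodes. A trajectory must then turn at every node. Fix $r,t>0$ with $r^2+t^2=1$. The Chalker--Coddington model is the network in which the entries of $S_x\in U(2)$ have modulus $r$ for left turns and $t$ for right turns. Its critical point is $r=t$. Up to a diagonal unitary equivalence, this is the random model of \cite{CC,ABJ1,ABJ2}. The lattice sites of \cite{ABJ1,ABJ} are our links, and their axes are our diagonals.

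To describe the cylinder we use the coordinates
\[
u=x_1-x_2,\qquad v=x_1+x_2,
\]
and call the level sets of $v$ layers and those of $u$ columns. Each link changes both $u$ and $v$ by $\pm1$. Each node has exactly one incoming and one outgoing link towards each adjacent layer, and likewise for columns. The even translations are those by $2\bZ\times2\bZ$. The mirrors are the layers, the columns, and the lines $v\pm u=s$ with $s$ odd.

The cylinder of perimeter $2M$ is obtained by taking $u$ modulo $2M$, with independent phases on its links. Its transfer matrix across two layers belongs to $U(M,M)$. The localisation length is $\xi_M=1/\lambda_M$, where $\lambda_M$ is the smallest non negative Lyapunov exponent. By \cite{ABJ1}, $\lambda_M>0$ for every $M$, and it does not depend on the quasienergy.

\begin{thm}\label{thm:main}
Let $r,t>0$ and $\kappa=\min(r^2,t^2)$.
\begin{enumerate}
\item On the plane, with $\alpha=c\kappa^3$, for all $L,N\ge1$ and every link $e$ pointing to the origin,
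\[
\tau_j^\pm(L)\le CL^{-\alpha},\qquad\bE\,\langle U^Ne,|X|\,U^Ne\rangle\le CN^{1/(1+\alpha)} .
\]
\item On the cylinder, for all $M\ge60$,
\[
\xi_M\le C\kappa^{-31}M^{66}.
\]
\end{enumerate}
\end{thm}

Together with the finiteness of $\xi_M$ for $M<60$, item 2 gives the bound stated in the introduction.

\begin{proof}[Proof of item 1]
A mirror parallel to an axis exchanges even and odd nodes. A diagonal mirror preserves parity and exchanges horizontal and vertical edges. In both cases $e\mapsto\tilde e$ permutes the links. Reflection and reversal each exchange left and right turns, so their composition preserves the moduli of the matrix entries. Two matrices in $U(2)$ with the same moduli differ only by phases on rows and columns. The model is thus mirror symmetric and Theorem \ref{thm:general} applies. The mean displacement from one link is at most four times the average over a period cell.
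\end{proof}

Proposition \ref{prop:pictures} and Lemma \ref{lem:back} hold on the cylinder with the same proofs, finite sums replacing sums per unit area. Let $\bt_L$ be the $M\times M$ block of $\Sigma^{\{1\le v\le L\}}$ which describes upward transmission. With $\|\cdot\|_2$ the Hilbert--Schmidt norm, put
\[
g(L):=\bE\|\bt_L\|_2^2 .
\]
This function is non increasing. We first reduce item 2 to an estimate at a single length, using a weak type inequality in the spirit of \cite{AENSS}.

\begin{lem}\label{lem:criterion}
There is a numerical constant $\varepsilon_0>0$ such that, if $L$ is even and $g(L)\le\varepsilon_0$, then $\xi_M\le L$.
\end{lem}

\begin{proof}
Let $K$ be a contraction and $d\zeta$ the normalised measure on $S^1$. The function $F(\zeta)=\langle\varphi,(1-\zeta K)^{-1}\varphi\rangle$ has non negative real part in the unit disc, so $|F|^{1/2}\le\sqrt2\operatorname{Re}F^{1/2}$. The mean value property, Fatou's lemma and polarisation give
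\[
\int|\langle\varphi,(1-\zeta K)^{-1}\psi\rangle|^{1/2}d\zeta\le C\|\varphi\|^{1/2}\|\psi\|^{1/2}.
\]
For independent standard complex Gaussian vectors $\eta,\eta'$ and a matrix $Y$, the variable $|\langle\eta,Y\eta'\rangle|$ has second moment $\|Y\|_2^2$ and fourth moment at most $4\|Y\|_2^4$. Its moment of order $\frac12$ is therefore at least $c\|Y\|_2^{1/2}$. Taking $\varphi=A^*\eta$ and $\psi=B\eta'$ and averaging, we get
\begin{equation}\label{eq:weak}
\int\|A(1-\zeta K)^{-1}B\|_2^{1/2}d\zeta\le C_0\|A\|_2^{1/2}\|B\|_2^{1/2},
\end{equation}
with $C_0$ independent of the size of the matrices.

The transmission matrix of two consecutive slabs is $\bt''(1-\br'\br'')^{-1}\bt'$. Here primes refer to the lower slab, double primes to the upper one, and $\br',\br''$ are the reflection blocks at the interface. Multiplying the phases of all upward links of the interface by $\zeta$ preserves their law, and it multiplies $\bt''$ and $\br''$ by $\zeta$. By \eqref{eq:weak} and the independence of the slabs, $\phi(L):=C_0\bE\|\bt_L\|_2^{1/2}$ is submultiplicative on the even integers.

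Choose $\varepsilon_0$ such that $C_0\varepsilon_0^{1/4}=\exp(-1)$. Then $\phi(kL)\le\exp(-k)$. By the Borel--Cantelli lemma, almost surely $\|\bt_{kL}\|\le\exp(-k)$ for all large $k$. Finally, if the transfer matrix of a slab has singular values $\exp(\pm y_i)$, then its transmission matrix has singular values $1/\cosh y_i$; this is the polar decomposition in $U(M,M)$, see \cite{B}. Hence $\lambda_M=-\lim_m\frac1m\log\|\bt_{2m}\|\ge2/L$.
\end{proof}

The main step is an alternative. Either a short cylinder already insulates, or it reflects every incoming channel into every outgoing one with a probability which is only polynomially small.

\begin{prop}\label{prop:alternative}
Let $M\ge60$, $R=\lfloor M/6\rfloor$ and $H=8(R-1)$. Then either $g(H)\le\varepsilon_0$, or
\[
w[e|\{1\le v\le H\}|f]\ge\theta:=c\kappa^{31}M^{-65}
\]
for all links $e$ from layer $0$ to layer $1$ and $f$ from layer $1$ to layer $0$ of the cylinder.
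\end{prop}

\begin{proof}
A picture whose nodes lie in at most $2M-2$ consecutive columns has the same weight on the plane and on the cylinder. We may therefore construct our pictures on the plane. All links $e$ in the statement are even translates of each other.

\medskip\noindent\emph{A short crossing.}
Let $e^+=(u_0,1)$ and
\[
Q=\{|u-u_0|\le R,\ 1\le v\le R\},\qquad\delta=1-w[e|Q|\{v=0\}].
\]
By conservation, $g(H)\le M\delta$. We may thus assume $\delta\ge\varepsilon_0/M$. Then pictures of weight at least $\delta/3$ leave $Q$ through its top or through one of its two lateral sides.

Put $b=2R+2$. For an integer $a$, a \emph{crossing of height} $k$ is a picture from layer $0$ to layer $k$ with nodes in $\{0<v<k\}$, whose nodes and end points all lie in $\{a\le u\le a+b\}$. We claim that, for some $a$, the crossings of height $R-1$ have weight at least $\delta/3$.

If the pictures above leave through the top, this follows by stopping. Suppose that they leave through the right side, the left side being analogous. Backward stopping on $Q\cap\{u\le u_0+1\}$ gives pictures of weight at least $\delta/3$ from column $u_0+1$ to column $u_0+R+1$. A quarter turn maps them to upward pictures between two layers at distance $R$. By stopping we remove the first or the last layer, so that they start from an even layer. An even translation proves the claim.

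\medskip\noindent\emph{A long crossing.}
Gluing the crossings of height $k$ across the mirror $\{v=k\}$ produces crossings of height $2k$. Here and in the gluings below at most $M$ last links occur. By \eqref{eq:glue}, a family of weight at least $M\omega$ thus produces one of weight at least $M\kappa\omega^2$. Start from $\omega_0=\varepsilon_0/(3M^2)$. After three gluings, the crossings of height $H$ have weight at least $M\kappa^7\omega_0^8$.

\medskip\noindent\emph{A turn.}
Let $\Lambda=\{a\le u\le a+b,\ 0<v<H\}$, and let $s$ be the odd integer with $s+a+b\in\{H-2,H-1\}$. Stop the crossings of height $H$ on $\Lambda\cap\{v-u>s\}$. The remaining nodes of $\Lambda$ satisfy $v\le H-2$, so every stopped picture ends by crossing the mirror $\{v-u=s\}$.

Glue across this mirror, which acts by $(u,v)\mapsto(v-s,u+s)$. The resulting pictures have weight at least $M\kappa^{15}\omega_0^{16}$. They start from layer $0$, have their nodes in
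\[
\Lambda'=\{-s<u\le a+b,\ 0<v<H\},
\]
and end in $\{u=-s,\ 0<v<H\}$. Moreover
\[
-s\le a-6R+12<a-M/2 .
\]
There are at most $M$ first links, so one of them carries a weight of at least $\kappa^{15}\omega_0^{16}$. We may take it to be $e$, with $a\le u_0\le a+b$.

\medskip\noindent\emph{A return.}
Let $1\le k\le M/2$. Stop the pictures which start with $e$ on $\Lambda'\cap\{u\le u_0-k\}$, and glue across the mirror $\{u=u_0-k\}$. By \eqref{eq:glue} we obtain pictures of total weight at least
\[
\kappa\,(\kappa^{15}\omega_0^{16})^2/M=c\kappa^{31}M^{-65}.
\]
They lead from $e$ to the link $f$ which goes down from $(u_0-2k,1)$. Their nodes lie in $\{0<v<H\}$ and in at most $2k+2b+1\le2M-2$ consecutive columns, so they fit on the cylinder.

The same construction with a mirror $\{v+u=s\}$ reaches the links going down from $(u_0+2k,1)$. For $k=0$, the picture with the single node $e^+$ has weight at least $\kappa$. This exhausts the links $f$ of the cylinder.
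\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, item 2]
In the first case of Proposition \ref{prop:alternative}, Lemma \ref{lem:criterion} gives $\xi_M\le H\le2M$.

In the second case, apply Lemma \ref{lem:back} to consecutive slabs of even thickness $L$ and $H$. The scattering matrix of the first slab is unitary with square blocks, so $\sum_ep_e=\sum_fq_f=\|\bt_L\|_2^2$. Therefore
\[
g(L)-g(L+H)\ge\theta\,\bE\|\bt_L\|_2^4\ge\theta\,g(L)^2 .
\]
It follows that $1/g(L+H)\ge1/g(L)+\theta$, and so $g((k+1)H)\le1/(k\theta)$ for all $k\ge1$. Take $k=\lceil1/(\varepsilon_0\theta)\rceil$. Lemma \ref{lem:criterion} then gives
\[
\xi_M\le(k+1)H\le C\kappa^{-31}M^{66}.\qedhere
\]
\end{proof}

\begin{rem}
By \cite{ABJ}, the Chalker--Coddington model admits a projection of non zero index for all $r,t>0$. Theorem \ref{thm:main} shows that this index is not accompanied by ballistic transport, even at $r=t$. The bounds are an effect of the disorder, since the model with constant phases is periodic and has purely absolutely continuous spectrum \cite{ABJ1}. The proof of item 1 also covers i.i.d.\ random moduli with $\kappa>0$, for instance Haar distributed scattering matrices.

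Our estimates do not determine the spectral type on the plane. The diffusive bound $\alpha=1$, the absence of absolutely continuous spectrum, and localisation for all $r\neq t$ remain open.
\end{rem}

\end{document}
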